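\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern}
\usepackage{a4wide}
\usepackage{amssymb,mathtools,mathrsfs}
\usepackage{microtype}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\HH}{\mathcal H^1}
\newcommand{\E}{\mathcal E}
\newcommand{\TT}{\mathscr T}
\newcommand{\db}{\bar\partial}
\newcommand{\dd}{\mathop{}\!\mathrm d}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\numberwithin{equation}{section}

\title{A short proof of the Mumford--Shah conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
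\begin{abstract}
We give a short proof of the planar Mumford--Shah conjecture, which was
recently established by Deangelis and by OpenAI. We show directly that the
discontinuity set of every global minimizer is connected. The argument uses
a second variation averaged over a complex parameter, the Cauchy transform,
and elementary comparisons, but no regularity theory. The classification of
global minimizers then follows from Bonnet's theorem of 1996 alone, without
the David--L\'eger and Bonnet--David theorems, and it is known to imply the
conjecture.
\end{abstract}

\maketitle

\section{Introduction and main result}\label{sec:introduction}

Mumford and Shah \cite{MS89} proposed to find the edges of an image $g$ by
minimizing an energy which depends on a closed set $K$ and on a function
$u$ that is free to jump across $K$. Fix an open set $\Omega\subset\R^2$, a
function $g\in L^\infty(\Omega;\R)$ and a number $\lambda\geq0$. The energy
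in a bounded open set $U\subset\Omega$ is
\begin{equation}\label{intro:energy}
 \E_\lambda(u,K;U)
 =\int_{U\setminus K}\bigl(|\nabla u|^2+\lambda|u-g|^2\bigr)\dd x
   +\HH(K\cap U),
\end{equation}
where $K\subset\Omega$ is relatively closed and countably
$\HH$-rectifiable, and $u\in W^{1,2}_{\mathrm{loc}}(\Omega\setminus K;\R)$.
They conjectured that a minimizing set consists of locally finitely many
$C^1$ arcs, which either end freely or meet in threes at equal angles. This
was proved in September 2026. The purpose of this paper is to give a
simpler proof.

\subsection*{Background and earlier results}

Minimizers exist by a theorem of De Giorgi, Carriero and Leaci
\cite{DGCL89}. David \cite{Dav96} and Ambrosio, Fusco and Pallara
\cite{AFP97} showed that $K$ is a $C^1$ arc near almost every one of its
points. An $\varepsilon$-regularity theorem near triple junctions is also
due to David, and regularity up to a free end was obtained by Andersson and
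Mikayelyan \cite{AM} and by De Lellis, Focardi and Ghinassi \cite{DLFG21}.
The books \cite{AFP,Dav05,DLF} give full accounts of the subject.

This theory reduces the conjecture to the classification of blow-up limits,
known as global minimizers. Bonnet \cite{Bon96}, who introduced them, found
all those for which $K$ is connected. Two long works later weakened his
hypothesis. Bonnet and David \cite{BD01} allowed $K$ to have further
components within a bounded region. David and L\'eger \cite{DL02} treated
the sets that separate the plane, and proved that $K$ cannot have two
unbounded components.

Deangelis \cite{Dea26} finished the classification by excluding bounded
components when $\R^2\setminus K$ is connected. He encloses such a
component in a compact, relatively open piece of $K$, and translates the
piece in two perpendicular directions. After optimizing the two second
variations, he finds equality in a Hodge decomposition, derives boundary
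conditions on the regular arcs of $K$, and concludes by unique
continuation. A second proof, by OpenAI \cite{OAI26}, applies finite
translations to the same piece. It shows that an interaction energy is
harmonic in the translation vector, hence constant, and then varies the
jump along a regular arc. Both proofs rely on the two David--L\'eger
theorems, on almost everywhere regularity, and on a topological lemma which
isolates the compact piece. Both also quote the classification in its
Bonnet--David form.

\subsection*{Main result}

A pair $(u,K)$ as above is \emph{admissible} if \eqref{intro:energy} is
finite whenever $U\Subset\Omega$. It is an \emph{absolute minimizer} if, in
addition, $\E_\lambda(u,K;U)\leq\E_\lambda(v,L;U)$ whenever
$U\subset\Omega$ is bounded and open and $(v,L)$ is an admissible pair that
agrees with $(u,K)$ outside a compact subset of $U$. The set $K$ is
\emph{reduced} if it has positive length in every neighborhood of each of
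its points.

\begin{theorem}[Planar interior regularity]\label{main:regularity}
Suppose that $(u,K)$ is an absolute minimizer of \eqref{intro:energy} with
$K$ reduced. Then each $x\in K$ is the center of a closed disc
$\overline{B_r(x)}\subset\Omega$ such that
\[
 K\cap\overline{B_r(x)}=\bigcup_{i=1}^m\gamma_i([0,\ell_i]),
 \qquad m\in\{1,2,3\},
\]
where the arcs have the following properties.
\begin{enumerate}[label=\textup{(\roman*)}]
\item Each $\gamma_i\in C^1([0,\ell_i];\R^2)$ is injective and has unit
speed. It starts at $x$, stays in $B_r(x)$ on $[0,\ell_i)$, and ends on
$\partial B_r(x)$.
\item Distinct arcs have only the point $x$ in common.
\item The initial directions $\tau_i=\gamma_i'(0)$ satisfy
\begin{equation}\label{intro:angles}
 \tau_1=-\tau_2\quad\text{if }m=2,\qquad
 \tau_i\cdot\tau_j=-\tfrac12\ \text{ for }i\neq j\quad\text{if }m=3.
\end{equation}
\end{enumerate}
Every compact subset of $\Omega$ contains only finitely many points with
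$m\neq2$.
\end{theorem}

\subsection*{Outline of the proof}

We prove that Bonnet's hypothesis always holds: the set $K$ of a global
minimizer is connected (Proposition~\ref{core:connected}). Identify $\R^2$
with $\CC$ and let $f=u_x-iu_y$, which is holomorphic in
$D=\CC\setminus K$. We deform the plane by $\operatorname{Id}+tX$, with $t$
complex, and average the energy over a small circle $|t|=\varepsilon$. The
resulting inequality contains a perfect square, which we cancel by solving
$\db G_X=f\,\db X$. What remains is the estimate
\[
 \Bigl|\int_D G_X'\,\db w\Bigr|
 \leq\|\nabla w\|_{L^2(D)}\,\|\partial_\tau X\|_{L^2(K)}.
\]
Here $\tau$ is the tangent to $K$, and the test function $w$, which may
jump across $K$, is supported where $X$ is locally constant.

Suppose that $K$ splits into two closed pieces, bounded or not, and let
$\chi$ equal $0$ near one and $1$ near the other. If $X$ is obtained by
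cutting off $\chi$ at distance $R$, the right-hand side is $O(R^{-1/2})$.
In the limit we find a solution of $\db H=f\,\db\chi$ which is locally
constant near $K$. The identity theorem, applied to $\chi f-H$ and
$(1-\chi)f+H$, then makes $u$ affine on a component of $D$ that borders
both pieces. A direct comparison shows that this is impossible.

The idea of translating a piece of $K$ in two directions while correcting
$u$, and the final splitting of a derivative of $u$, are due to Deangelis
\cite{Dea26}. Lemma~\ref{core:average} is in substance the sum of his
second variations for $X$ and $iX$, before optimization. Complexified
second variations are familiar from the theory of harmonic maps and minimal
surfaces \cite{SY80,Mic84}, and the comparisons in Lemma~\ref{core:affine}
are of a standard kind, cf.\ \cite{Dav05}. The new points are the estimate
above, its use to translate \emph{unbounded} pieces, and the replacement of
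regular arcs by the elementary Lemma~\ref{core:jump}. They remove the need
for the David--L\'eger and Bonnet--David theorems, almost everywhere
regularity, the topological lemma and the orthogonal projections. The
passage from the classification to Theorem~\ref{main:regularity} still
rests on $\varepsilon$-regularity, as it does in \cite{Dea26,OAI26}.

Section~\ref{sec:reduction} states the published results that we use.
Section~\ref{sec:core} contains the proof of connectedness.

\section{Reduction to a global classification}\label{sec:reduction}

By a \emph{global minimizer} we mean a generalized global minimizer in the
sense of \cite[Definition~2.2.4]{DLF}, that is, a limit on $\R^2$ of
rescaled reduced absolute minimizers. The definition also records relative
additive constants between the components of $\R^2\setminus K$. These play
no role here and are omitted from the notation.

Every global minimizer $(u,K)$ has the following basic properties
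\cite[Lemma~2.1.2, Definition~2.2.2 and Theorem~2.2.3]{DLF}.
\begin{enumerate}[label=\textup{(G\arabic*)}]
\item\label{G:class} The set $K$ is closed, reduced and countably
$\HH$-rectifiable, and $u\in W^{1,2}(B_R\setminus K)$ for all $R>0$.
\item\label{G:growth} $\E_0(u,K;B_R)\leq2\pi R$ for all $R>0$.
\item\label{G:min} Let $(v,L)$ be an admissible pair that agrees with
$(u,K)$ outside a compact subset $Z$ of $B_R$. Suppose that any two points
outside $Z\cup K$ which lie in different components of $\R^2\setminus K$
also lie in different components of $\R^2\setminus L$. Then
$\E_0(u,K;B_R)\leq\E_0(v,L;B_R)$.
\end{enumerate}
A pair $(v,L)$ as in \ref{G:min} will be called a \emph{competitor}.

There are four \emph{models}. In the first three, $u$ is locally constant
off $K$, and $K$ is empty, a line, or three half-lines leaving one point at
equal angles. The fourth is the crack tip
\[
 K=[0,\infty)\times\{0\},\qquad
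 u(re^{i\vartheta})=c\pm\sqrt{2r/\pi}\,\cos(\vartheta/2)
 \quad(0<\vartheta<2\pi),
\]
together with its images under rigid motions. We use two theorems about
these models.

\begin{theorem}[{Bonnet \cite[Theorem~4.1]{Bon96}}]\label{known:bonnet}
A global minimizer whose set $K$ is empty or connected is one of the four
models.
\end{theorem}

In the terminology of \cite{DLF}, this is the connected case of
Theorem~1.4.6 there.

\begin{theorem}[{\cite[Theorems~1.4.5 and~1.3.3]{DLF}}]\label{known:reduction}
Assume that every global minimizer is one of the four models. Let $(u,K)$
be an absolute minimizer of \eqref{intro:energy} with $K$ reduced, and let
$x\in K$. Then, in a neighborhood of $x$, the set $K$ is the union of
$m\in\{1,2,3\}$ embedded arcs which start at $x$, are otherwise disjoint,
are $C^1$ up to $x$, and have initial directions satisfying
\eqref{intro:angles}.
\end{theorem}

The monograph works with $\lambda\leq1$ and with bounded $u$. As noted in
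\cite{Dea26}, these normalizations are harmless. The rescaling
$r^{-1/2}u(x+r\,\cdot)$ replaces $\lambda$ by $\lambda r^2$ and keeps the
datum bounded. Moreover, almost every small circle around $x$ meets $K$ in
a finite set, off which $u$ has a square-integrable tangential derivative.
Hence $|u|\leq M$ on such a circle, for some $M\geq\|g\|_\infty$.
Truncating $u$ at $\pm M$ in the enclosed disc does not increase the
energy, so it gives a bounded minimizer in that disc with the same set $K$.

The conclusion of Theorem~\ref{known:reduction} implies
Theorem~\ref{main:regularity}. Indeed, parametrize the arcs by arclength.
Since $\frac{\mathrm d}{\mathrm ds}|\gamma_i(s)-x|\to1$ as $s\downarrow0$,
each arc meets a sufficiently small disc $\overline{B_r(x)}$ in an initial
subarc, of which only the last point lies on $\partial B_r(x)$. All points
of $K\cap B_r(x)$ other than $x$ have $m=2$. As $K$ is relatively closed,
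the points with $m\neq2$ have no accumulation point in $\Omega$.

It therefore remains to classify the global minimizers. The proof of
Theorem~\ref{known:reduction} in \cite{DLF} does invoke the David--L\'eger
and Bonnet--David theorems. These are special cases of the classification,
Theorem~\ref{core:classification}, which we derive from
\ref{G:class}--\ref{G:min} and Theorem~\ref{known:bonnet} only.

\section{Complex variations and global classification}\label{sec:core}

Throughout this section, $(u,K)$ is a global minimizer and
$D=\CC\setminus K$. We do not assume that $D$ is connected.

\subsection{Admissible variations and the Cauchy transform}

Let $\TT$ be the space of functions in $W^{1,2}(D;\CC)$ whose support in
the plane is compact. This support may meet $K$. Derivatives of such
functions are taken in $D$, and $\|\cdot\|_2$ is the norm of $L^2(D)$. Note
that $K$ has zero area. The competitors $(u+tw,K)$ give
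\begin{equation}\label{core:weak}
 \int_D\nabla u\cdot\nabla w=0\qquad\text{for all real }w\in\TT.
\end{equation}
Write $\partial=\frac12(\partial_x-i\partial_y)$ and
$\db=\frac12(\partial_x+i\partial_y)$. By \eqref{core:weak}, the function
\[
 f=2\partial u
\]
is holomorphic in $D$, and $|f|=|\nabla u|$. For
$X\in C_c^\infty(\CC;\CC)$ we set
\[
 \|X\|_K^2=\int_K|\partial_\tau X|^2\dd\HH,
\]
where $\tau$ is a unit approximate tangent to $K$. Finally, we fix
$\theta\in C_c^\infty(B_2;[0,1])$ with $\theta=1$ on $B_1$, and put
$\theta_R(z)=\theta(z/R)$.

Our goal is the following statement.

\begin{proposition}[Connectedness]\label{core:connected}
The set $K$ is empty or connected.
\end{proposition}

\begin{lemma}[Averaged second variation]\label{core:average}
For all $X\in C_c^\infty(\CC;\CC)$ and $\psi\in\TT$,
\begin{equation}\label{core:levi}
 2\|\db\psi-f\,\db X\|_2^2+\|\partial\psi\|_2^2-\|\db\psi\|_2^2
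 +\tfrac14\|X\|_K^2\geq0.
\end{equation}
\end{lemma}

\begin{proof}
For small $t\in\CC$, the map $\Phi_t=\operatorname{Id}+tX$ is a
diffeomorphism which is the identity outside a compact set. Define $u_t$ by
$u_t\circ\Phi_t=u+\re(t\psi)$. Then $(u_t,\Phi_t(K))$ is a competitor. Put
\[
 \alpha=1+t\,\partial X,\qquad \beta=t\,\db X,\qquad \mu=\beta/\alpha,
 \qquad p=2\partial(u_t\circ\Phi_t)=f+t\,\partial\psi+\overline{t\,\db\psi}.
\]
The Jacobian of $\Phi_t$ is $J=|\alpha|^2-|\beta|^2$. For
$q=2(\partial u_t)\circ\Phi_t$, the chain rule gives
$p=\alpha q+\overline{\beta q}$, so that
$Jq=\bar\alpha p-\overline{\beta p}$. The Dirichlet integrand of $u_t$,
pulled back by $\Phi_t$, is therefore
\[
 J|q|^2=\frac{|p-\overline{\mu p}|^2}{1-|\mu|^2}
 =|p|^2+2|\mu p|^2-2\re(\mu p^2)+O(|t|^3|p|^2).
\]
Take the mean over the circle $|t|=\varepsilon$. Of the monomials in
$t,\bar t$ of degree at most two, only $1$ and $t\bar t$ survive. Since
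$\mu=t\,\db X+O(t^2)$ is holomorphic in $t$, the mean of $J|q|^2$ is
\[
 |f|^2+\varepsilon^2\Bigl(|\partial\psi|^2+|\db\psi|^2+2|f\,\db X|^2
   -4\re\bigl(f\,\db X\,\overline{\db\psi}\bigr)\Bigr)
 +O\bigl(\varepsilon^3(|f|^2+|\nabla\psi|^2)\bigr).
\]
The coefficient of $\varepsilon^2$ equals
$2|\db\psi-f\,\db X|^2+|\partial\psi|^2-|\db\psi|^2$.

By the area formula \cite[Theorem~2.91]{AFP}, the length element of
$\Phi_t(K)$ is $|\tau+t\,\partial_\tau X|$. Its mean is
$1+\frac14\varepsilon^2|\partial_\tau X|^2+O(\varepsilon^3)$. All these
remainder bounds are uniform in space. Integrate over a disc containing the
supports of $X$ and $\psi$, apply \ref{G:min}, divide by $\varepsilon^2$
and let $\varepsilon\to0$.
\end{proof}

To cancel the first term of \eqref{core:levi}, we use the Cauchy transform
\[
 G_X=\frac1{\pi z}*(f\,\db X).
\]
Since $f\,\db X$ is square integrable and compactly supported, we have
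$G_X\in W^{1,2}_{\mathrm{loc}}(\CC)$, $\db G_X=f\,\db X$ in $\CC$, and
$G_X=O(1/|z|)$ at infinity \cite[Chapter~4]{AIM}. By Liouville's theorem,
no other solution of this equation tends to zero at infinity. On any open
set where $X$ is locally constant, $G_X$ is holomorphic, also across $K$.

\begin{lemma}\label{core:estimate}
Let $w\in\TT$, and let $X\in C_c^\infty(\CC;\CC)$ be locally constant near
$\supp w$. Then
\[
 \Bigl|\int_DG_X'\,\db w\Bigr|\leq\|\nabla w\|_2\,\|X\|_K.
\]
\end{lemma}

\begin{proof}
Let $B_R$ contain the supports of $X$ and $w$, and put $h=\theta_RG_X$.
Since $h\in W^{1,2}(\CC)$, integration by parts gives
$\|\partial h\|_2=\|\db h\|_2$. Also
$\db h-f\,\db X=G_X\,\db\theta_R$. On $\supp w$, both this function and
$\db h$ vanish, while $\partial h=G_X'$. Hence \eqref{core:levi} with
$\psi=h+\bar w$ reads
\[
 2\|G_X\,\db\theta_R\|_2^2+\|\partial w\|_2^2+\|\db w\|_2^2
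 +2\re\int_DG_X'\,\db w+\tfrac14\|X\|_K^2\geq0.
\]
The first term is $O(R^{-2})$. Letting $R\to\infty$ and replacing $w$ by
$sw$, we get
\[
 \tfrac12|s|^2\|\nabla w\|_2^2+2\re\Bigl(s\int_DG_X'\,\db w\Bigr)
 +\tfrac14\|X\|_K^2\geq0\qquad\text{for all }s\in\CC.
\]
This gives the estimate, even with an extra factor $8^{-1/2}$ on the right.
\end{proof}

\subsection{Two comparison lemmas}

The first lemma says that test functions detect every part of $K$.

\begin{lemma}\label{core:jump}
If an open disc $U$ meets $K$, there is $w\in\TT$ with $\supp w\subset U$
and $\int_D\db w=1$.
\end{lemma}

\begin{proof}
Otherwise $\int_D\db(\eta v)=0$ for all real $\eta\in C_c^\infty(U)$ and
all real $v\in W^{1,2}(U\setminus K)$. Taking real and imaginary parts, we
see that every such $v$ belongs to $W^{1,2}(U)$. Applied to the indicator
functions of the components of $D$, this shows that only one component
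meets $U$. Applied to $u$, it then shows that $(u,K\setminus U)$ is a
competitor. This competitor saves the length $\HH(K\cap U)>0$, contrary to
\ref{G:min}.
\end{proof}

\begin{lemma}\label{core:affine}
If $u$ is affine on a component $W$ of $D$, then $\partial W$ is empty or
connected.
\end{lemma}

\begin{proof}
We show that $W$ is convex and is not a strip. This suffices, because
strips are the only open convex planar sets with disconnected boundary.

Let $\xi$ be the value of $\nabla u$ on $W$. Testing \eqref{core:weak} with
$\eta\mathbf 1_W$, for $\eta\in C_c^\infty(\R^2)$, gives
$\xi\cdot\nabla\mathbf 1_W=0$ in the sense of distributions. If
$\xi\neq0$, then $W$ has full measure in $W+\R\xi$, and this set is convex
because $W$ is connected. In all cases, therefore,
\begin{equation}\label{core:hull}
 |\xi|^2\,|\operatorname{conv}(W)\setminus W|=0.
\end{equation}

\emph{Convexity.} Let $T$ be a closed nondegenerate triangle with two sides
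in $W$. Let $I$ be its third side and $e$ a unit vector along $I$. Replace
$u$ on $T$ by the affine extension of $u|_W$, and $K$ by
$L=(K\setminus T)\cup(I\setminus W)$. This gives a competitor, since
$\CC\setminus L$ is the disjoint union of the open sets
$W\cup\operatorname{int}T$ and $V\setminus T$, where $V$ runs over the
other components of $D$. By \eqref{core:hull}, the Dirichlet energy does
not increase. Hence
\[
 \HH(K\cap T)\leq\HH(I\setminus W)\leq\int_{K\cap T}|\tau\cdot e|\dd\HH.
\]
For the second inequality, note that the perpendicular drawn into $T$ from
a point of $I\setminus W$ ends in $W$, and so meets $\partial W\subset K$.
Thus the orthogonal projection of $K\cap T$ covers $I\setminus W$, and the
area formula applies.

It follows that $\tau=\pm e$ almost everywhere on $K\cap T$. Slightly
prolonging one of the two sides in $W$ gives a larger triangle with a
different $e$, so $\HH(K\cap T)=0$. The same holds after prolonging both
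sides. Thus $K$ has zero length near $T$, and $T\subset W$ because $K$ is
reduced. We can therefore remove the intermediate vertices of any polygonal
path in $W$, one at a time. Hence $W$ is convex.

\emph{Strips.} Suppose that $W=\{0<\im z<d\}$ in suitable coordinates, and
let $P=\{\im z\geq d\}$. For large $R$, the map
$\Phi=\operatorname{Id}-i\,d\,\theta_R$ is a diffeomorphism whose
differential is within $C/R$ of the identity, and
$P\subset\Phi(P)\subset\{\im z\geq0\}$. Set
\[
 L=\Phi(K\cap P)\cup(K\setminus P),\qquad
 v=u\circ\Phi^{-1}\ \text{ on }\Phi(P),\qquad v=u\ \text{ elsewhere}.
\]
The complement of $L$ is the disjoint union of the open sets
$\Phi(D\cap P)$, $W\setminus\Phi(P)$ and $D\cap\{\im z<0\}$, so $(v,L)$ is
a competitor. The segment $\partial P\cap B_R\subset K$ is longer than $R$,
and $\Phi$ translates it into the real axis, which already lies in
$K\setminus P$. Consequently
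\[
 \E_0(v,L;B_{3R})\leq(1+C/R)\,\E_0(u,K;B_{3R})-R.
\]
In view of \ref{G:growth}, this contradicts \ref{G:min} for large $R$.
\end{proof}

\subsection{Connectedness and classification}

\begin{proof}[Proof of Proposition~\ref{core:connected}]
Suppose that $K$ is the disjoint union of two nonempty closed sets $K_0$
and $K_1$. Choose $\chi\in C^\infty(\CC;[0,1])$ with $\chi=0$ near $K_0$
and $\chi=1$ near $K_1$, and put $X_R=\theta_R\chi$. On $K$ we have
$\nabla\chi=0$, and so $|\nabla X_R|\leq C/R$. By \ref{G:growth},
\begin{equation}\label{core:cheap}
 \|X_R\|_K\leq CR^{-1/2}.
\end{equation}
No bound on $\nabla\chi$ away from $K$ will be needed.

\smallskip
\emph{Step 1: passage to the limit.}
By Lemma~\ref{core:jump}, we can fix $w_0\in\TT$ with $\int_D\db w_0=1$. We
claim that the functions
\[
 H_R=G_{X_R}-\int_DG_{X_R}\,\db w_0
\]
converge locally uniformly in $\CC$ as $R=2^j\to\infty$.

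Fix $\rho\geq1$ with $\supp w_0\subset B_\rho$. For $\zeta\in B_\rho$ and
$R\geq2\rho$, put
\[
 X=X_{2R}-X_R,\qquad Y=\frac{X}{z-\zeta}.
\]
Both fields are smooth, vanish on $B_R$, and are supported in $B_{4R}$. On
$K$ their gradients are bounded by $C/R$, so
$\|X\|_K+\|Y\|_K\leq CR^{-1/2}$. The function
$(G_X-G_X(\zeta))/(z-\zeta)$ is holomorphic near $\zeta$, tends to zero at
infinity, and has $\db$-derivative $f\,\db Y$. It is therefore equal to
$G_Y$. Differentiating this equality in $B_R$ gives
\[
 G_X(\zeta)-G_X=(z-\zeta)^2G_Y'-(z-\zeta)G_X'.
\]
Multiply by $\db w_0$ and integrate over $D$, to obtain
\[
 H_{2R}(\zeta)-H_R(\zeta)
 =\int_DG_Y'\,\db\bigl((z-\zeta)^2w_0\bigr)
  -\int_DG_X'\,\db\bigl((z-\zeta)w_0\bigr).
\]
By Lemma~\ref{core:estimate}, the right-hand side is $O(R^{-1/2})$,
uniformly for $\zeta\in B_\rho$. These bounds are summable over $R=2^j$,
which proves the claim. The limit $H$ satisfies
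\begin{equation}\label{core:dbar}
 \db H=f\,\db\chi\qquad\text{in }\CC.
\end{equation}

\smallskip
\emph{Step 2: $H$ is locally constant near $K$.}
Let $U$ be an open disc, centered at a point of $K$, on which $\chi$ is
constant. For large $R$, the function $H_R$ is holomorphic in $U$, so
$G_{X_R}'=H_R'\to H'$ locally uniformly there. Lemma~\ref{core:estimate}
and \eqref{core:cheap} give
\[
 \int_DH'\,\db w=0\qquad\text{for all }w\in\TT\text{ with }\supp w\subset U.
\]
Suppose that $H'\neq0$ at a point of $K\cap U$. For $w$ supported in a
small disc around that point, we may replace $w$ by $w/H'$ and find
$\int_D\db w=0$. This contradicts Lemma~\ref{core:jump}. Thus $H'=0$ on
$K\cap U$. A reduced set has no isolated points, so $H$ is constant in $U$.

\smallskip
\emph{Step 3: the contradiction.}
On a segment joining $K_0$ to $K_1$, choose $z_0\in K_0$ and $z_1\in K_1$
at minimal distance. The open segment between them lies in a component $W$
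of $D$. The set $\partial W\subset K$ contains $z_0$ and $z_1$, so it is
disconnected.

By \eqref{core:dbar}, the functions
\[
 \chi f-H\qquad\text{and}\qquad(1-\chi)f+H
\]
are holomorphic in $W$. The first equals $-H$ near $z_0$, and the second
equals $H$ near $z_1$. By Step~2 and the identity theorem, both are
constant in $W$, and so is their sum $f$. Thus $u$ is affine on $W$,
contrary to Lemma~\ref{core:affine}.
\end{proof}

\begin{remark}
If one grants the inputs used in \cite{Dea26,OAI26}, then Step~1 and
Lemma~\ref{core:affine} can both be deleted. By the David--L\'eger theorems
\cite[Theorem~4.4.1 and Corollary~4.4.3]{DLF}, a disconnected $K$ has
connected complement and has a bounded component. By the \v Sura-Bura
theorem, this component has arbitrarily small compact open neighborhoods in
$K$. So $K_1$ and $\supp\chi$ can be chosen compact. Then $\|\chi\|_K=0$,
and Step~2 applies directly to $H=G_\chi$. Step~3 makes $u$ affine on
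$W=D$, so all of $K$ can be removed, which contradicts minimality.
\end{remark}

\begin{theorem}[Classification of global minimizers]\label{core:classification}
Every global minimizer is one of the four models.
\end{theorem}

\begin{proof}
By Proposition~\ref{core:connected}, Theorem~\ref{known:bonnet} applies.
\end{proof}

This verifies the hypothesis of Theorem~\ref{known:reduction}, and
Theorem~\ref{main:regularity} follows as explained in
Section~\ref{sec:reduction}.

\end{document}
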